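\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{cons}[equation]{Construction}
\newtheorem{notation}[equation]{Notations}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\Ob}{\mathcal{O}^{b}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title{The Levi Problem for Domains over Smooth $p$-Adic Stein Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

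\begin{document}
\maketitle

\begin{abstract}
By theorems of Oka and Docquier--Grauert, a locally Stein domain over a complex Stein manifold is Stein. We prove the same statement for Berkovich spaces over any non-trivially valued non-archimedean field of positive residue characteristic. We also obtain the non-archimedean Behnke--Stein theorem on increasing unions, and we show that connected \'etale covering spaces of smooth Stein spaces are Stein.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field that is complete for a non-trivial non-archimedean absolute value, and let $X$ be a $k$-analytic space without boundary. One calls $X$ a Stein space if it has an exhaustion by affinoid domains
\[U_1\Subset U_2\Subset U_3\Subset\cdots\]
such that every restriction map $\CO(U_{m+1})\to\CO(U_m)$ has dense image. Affine varieties, open polydiscs and Drinfeld's symmetric spaces are examples. Kiehl \cite{Kie} introduced these spaces and proved Cartan's Theorems A and B for them.

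An \'etale morphism $\pi:\Omega\to X$, for example an open immersion, is called locally Stein if every point of $X$ has an open neighborhood $V$, in the Berkovich topology, such that $\pi^{-1}(V)$ is Stein. The Levi problem, in its local form, asks whether $\Omega$ is Stein when $X$ is Stein and $\pi$ is locally Stein. Over the complex numbers, Oka \cite{Oka9} gave a positive answer when $X$ is an affine space, and Docquier and Grauert \cite{DG} extended it to all Stein manifolds.

In the non-archimedean setting, curves are well understood \cite{LvdP}. In higher dimension, Liu \cite{Liu} constructed compact spaces that satisfy Theorem B and are not affinoid. Maculan and Poineau \cite{MP} showed that, for spaces without boundary, Kiehl's definition is equivalent to holomorphic convexity together with holomorphic separability, and also to the vanishing of coherent cohomology after all extensions of the ground field. These criteria are global. To our knowledge, the Levi problem has remained open even for open subsets of the affine plane.

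In this paper, we solve it for smooth $X$ in positive residue characteristic (Theorem \ref{Main}):

\begin{quote}\itshape
Assume that $k$ has residue characteristic $p>0$. If $X$ is a smooth Stein space over $k$ and $\Omega\to X$ is \'etale and locally Stein, then $\Omega$ is Stein.
\end{quote}

The field $k$ may have characteristic $0$ or $p$, and nothing is assumed about the shape of the boundary of $\Omega$. We do not treat singular $X$ or residue characteristic zero.

The complex proofs start from the distance to the boundary, which tends to zero at the boundary. Here this fails: on the open unit polydisc the distance is constant. What the distance does provide is a reduction to \emph{thick} domains, namely bounded domains that are stable under translation by a fixed small polydisc. Such domains have no complex counterpart, and all the difficulty lies in them. We show that on a thick Stein domain, additive Cousin problems with bounded data have bounded solutions. For a single smooth affinoid, bounds of this kind are due to Bartenwerfer \cite{Bar}, but we need a bound that does not deteriorate along an exhaustion. We obtain it by solving the problem on a perfectoid cover, using Scholze's almost vanishing theorem \cite{Sch}, and returning by a normalized trace in the style of Tate \cite{Tate}. The norm of this trace is controlled by the thickness alone. Bounded functions form Banach spaces, so local solutions can then be glued by a convergent iteration. Finally, we deduce holomorphic convexity from the compactness of the Berkovich spectrum of a Banach algebra.

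Several of the devices are borrowed. Splitting a Banach algebra off a perfectoid one is the idea behind the sousperfectoid rings of Hansen and Kedlaya (see \cite[\S6.3]{SW}). Making an \'etale map finite by adding $p$-th powers follows Kedlaya \cite{Ked} and Achinger \cite{Ach}. Passing to a graph in one more variable, and inducting on hyperplane sections, go back to Oka \cite{Oka1}. The reduction to affine space by a normal bundle follows \cite{DG}.

The proof needs less than the stated hypothesis: it is enough that each $\pi^{-1}(V)$ be an increasing union of Stein open subsets. As a result we also get the analogue of the theorem of Behnke and Stein \cite{BS}: an increasing union of a sequence of Stein open subsets of a smooth Stein space is Stein (Corollary \ref{Union}). Another consequence concerns covering spaces in the sense of de Jong (Corollary \ref{Cover}).

\section{Preliminaries}

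\subsection{Stein spaces and holomorphic convexity}

This subsection reduces the Stein property to the compactness of hulls, and shows that it can be checked over a larger field.

\begin{notation}
Throughout, $k$ is complete for a non-trivial non-archimedean absolute value and has residue characteristic $p>0$. Analytic spaces are separated, strictly analytic Berkovich spaces \cite{Ber90,Ber93}. The words \emph{\'etale} and \emph{smooth} have the meaning of \cite{Ber93}. In particular, smooth spaces have no boundary and \'etale morphisms are open. Field extensions are complete and isometric.

For a tuple $f=(f_i)$ we put $|f|=\max_i|f_i|$, and $|f|_K$ is the supremum of $|f|$ on a set $K$. Reduced affinoid algebras carry the supremum norm, which is complete \cite[6.2.4/1]{BGR}. We write $\BB^n(\rho)$ for the closed polydisc of radius $\rho$ about the origin, $\BB^n=\BB^n(1)$, and $\BD$ for the open unit disc.
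\end{notation}

Let $U$ be an affinoid domain in a space without boundary, and let $K\subset U$ be compact. We write $K\Subset U$ if $K$ lies in the topological interior of $U$. This holds if and only if there is a closed immersion $y:U\to\BB^N$ with $|y|_K<1$ (see \cite[\S2.5]{Ber90}).

\begin{dfn}
Let $X$ be an analytic space without boundary.
\begin{enumerate}[(1)]
\item $X$ is \emph{Stein} if it is a union of affinoid domains $U_1\Subset U_2\Subset\cdots$ such that each map $\CO(U_{m+1})\to\CO(U_m)$ has dense image.
\item $X$ is \emph{ind-Stein} if it is the union of an increasing sequence of Stein open subsets.
\item A morphism $\pi:\Omega\to X$ is \emph{locally ind-Stein} if $X$ is covered by open subsets $V$ for which $\pi^{-1}(V)$ is ind-Stein.
\item The \emph{hull} in $X$ of a compact subset $K$ is the closed set
\[\widehat K=\{x\in X: |f(x)|\le|f|_K\text{ for all }f\in\CO(X)\}.\]
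\end{enumerate}
\end{dfn}

\begin{rem}
\label{Stable}
We use the following standard facts freely.
\begin{enumerate}[(1)]
\item If $X$ is Stein, then $\CO(X)$ has dense image in each $\CO(U_m)$, and $U_m$ is a Weierstrass domain in every later $U_{m'}$. So $U_m$ is its own hull, and hulls of compact sets are compact.
\item The class of Stein spaces is stable under field extensions, products, finite disjoint unions, finite covers and passage to closed subspaces. It is also stable under passage to the open subsets $\{|g|<b\}$ and $\{|g|>a\}$, for $g\in\CO(X)$ and $a,b>0$. For the last assertion, intersect $U_m$ with $\{|g|\le b_m\}$ or $\{|g|\ge a_m\}$, where $b_m\uparrow b$ and $a_m\downarrow a$. The same statements follow for ind-Stein spaces.
\end{enumerate}
\end{rem}

\begin{lem}
\label{Poly}
Let $\Omega$ be a smooth space that has a morphism $z:\Omega\to\BA^n$ with discrete fibers. Let $K\subset\Omega$ be a compact set whose hull is compact, and let $N$ be a neighborhood of $\widehat K$. Then there are an affinoid domain $P$ with $\widehat K\Subset P\subset N$ and a tuple $f\in\CO(\Omega)^r$ such that $P$ is open and closed in $\{|f|\le1\}$.
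\end{lem}

\begin{proof}
We may take $N$ open and relatively compact. For each $x\in\partial N$ there is a function that is larger at $x$ than on $K$. After raising it to a power and multiplying by a constant, it is $>1$ at $x$ and $<1$ on $K$. By compactness of $\partial N$ we obtain a tuple $f$ and $\epsilon>0$ with $|f|_K<1$ and $|f|>1+\epsilon$ on $\partial N$. We add to $f$ small non-zero multiples of the $z_i$.

Consider the morphism $f$ from $N\cap\{|f|<1+\epsilon\}$ to the open polydisc of radius $1+\epsilon$. It is topologically proper and without boundary, and its fibers are finite. Hence it is finite \cite[Corollary 3.3.8]{Ber90}. Let $P$ be the preimage of $\BB^r$.
\end{proof}

\begin{lem}
\label{Runge}
Let a smooth space $\Omega$ be the union of $\sigma$-compact open subsets $\Omega_1\subset\Omega_2\subset\cdots$, each having a morphism with discrete fibers to an affine space. Assume that, for every $j$, the hull in $\Omega_{j+1}$ of any compact subset of $\Omega_j$ is a compact subset of $\Omega_j$. Then $\Omega$ is Stein.

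In particular, a $\sigma$-compact space that is \'etale over $\BA^n$ is Stein as soon as all its compact subsets have compact hulls.
\end{lem}

\begin{proof}
Choose compact sets $K_j\subset\Omega_j$ that cover $\Omega$, and put $P_0=\emptyset$. Applying Lemma \ref{Poly} inside $\Omega_{j+1}$, we find inductively affinoid domains $P_j$ with $K_j\cup P_{j-1}\Subset P_j\subset\Omega_j$. The functions that define $P_j$ are analytic on $\Omega_{j+1}\supset P_{j+1}$. So $P_j$ is open and closed in a Weierstrass domain of $P_{j+1}$, and $\CO(P_{j+1})\to\CO(P_j)$ has dense image. For the last statement take $\Omega_j=\Omega$.
\end{proof}

\begin{lem}
\label{Expand}
Let $\Omega$ be a smooth $\sigma$-compact space over $k$, and let $Y$ be a $k$-affinoid algebra or a field extension of $k$. Every analytic function $F$ on $\Omega\hot_kY$ can be written as
\[F=\sum_i f_i\otimes e_i,\qquad f_i\in\CO(\Omega),\quad e_i\in Y,\quad\|e_i\|\le1,\]
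where, for each affinoid domain $W\subset\Omega$, we have $|f_i|_W\to0$ and $|f_i|_W\le c\,\|F\|_{\CO(W)\hot Y}$. The constant $c$ depends only on $k$.
\end{lem}

\begin{proof}
Cover $\Omega$ by the interiors of countably many affinoid domains. There is a closed subspace $Y_0\subset Y$ of countable type such that $F\in\CO(W)\hot Y_0$ for each of these domains $W$. Here $\CO(W)\hot Y_0\to\CO(W)\hot Y$ is isometric \cite[Proposition 17.4]{NFA}. Fix $\varpi\in k$ with $0<|\varpi|<1$. The space $Y_0$ has a $\frac12$-orthogonal Schauder basis $(e_i)$ with $|\varpi|\le\|e_i\|\le1$ \cite[\S2.7.2]{BGR}. Taking the coefficient of $e_i$ has norm at most $c=2/|\varpi|$ and commutes with restriction. So the coefficients of $F$ glue to functions $f_i$ on $\Omega$, which tend to zero uniformly on compact sets. The series therefore represents $F$ on every affinoid domain, and the bound follows.
\end{proof}

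\begin{lem}
\label{Descent}
Let $\Omega$ be \'etale over $\BA^n_k$ and let $C/k$ be a field extension. If $\Omega_C$ is Stein, then so is $\Omega$.
\end{lem}

\begin{proof}
The projection $\Omega_C\to\Omega$ is surjective, so $\Omega$ is $\sigma$-compact. Let $K$ be a finite union of affinoid domains $W_j$, and let $x'\in\Omega_C$ lie over a point $x\in\widehat K$. For $F\in\CO(\Omega_C)$, Lemma \ref{Expand} gives
\[|F(x')|\le\sup_i|f_i(x)|\le\sup_i|f_i|_K\le c\max_j\|F\|_{\CO(W_j)\hot C}.\]
Applying this to the powers of $F$, we get $|F(x')|\le|F|_{K_C}$. Thus $\widehat K$ lies in the image of the hull of $K_C$, and so it is compact. Now use Lemma \ref{Runge}.
\end{proof}

\subsection{Translations on Riemann domains}

Here we study the points of a domain that lie at a given distance from its boundary.

\begin{dfn}
A field extension $C$ of $k$ is \emph{big} if it is algebraically closed and spherically complete, and $|C^\times|=\mathbb R_{>0}$. Every extension of $k$ is contained in a big one.
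\end{dfn}

From here until the end of Section 3, the ground field is a big field $C$. Recall that the $C$-points are dense in any analytic space over $C$. So on a reduced space, bounds and identities between functions can be checked at $C$-points.

\begin{dfn}
A \emph{Riemann domain} is an analytic space $\Omega$ together with an \'etale morphism $z=(z_1,\dots,z_n):\Omega\to\BA^n$.
\end{dfn}

\begin{cons}
Let $\Omega$ be a Riemann domain and $\rho>0$. We let $\Omega[\rho]$ be the set of points $x\in\Omega$ such that, for some extension $L$ of the residue field $\mathcal H(x)$, the morphism
\[\BB^n(\rho)_L\to\BA^n,\qquad u\mapsto z(x)+u\]
has a lift to $\Omega$ that sends $0$ to the $L$-point $x$. Such a lift is unique, because the polydisc is connected and $z$ is \'etale and separated.
\end{cons}

\begin{lem}
\label{Transl}
The set $\Omega[\rho]$ is open, and we have $\Omega[\rho]=\bigcup_{s>\rho}\Omega[s]$ and $\Omega=\bigcup_{\rho>0}\Omega[\rho]$. The lifts above define a morphism
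\[\Omega[\rho]\times\BB^n(\rho)\to\Omega[\rho],\qquad(x,u)\mapsto x+u.\]
\end{lem}

\begin{proof}
We use twice that an \'etale morphism is a local isomorphism at any point where the residue field extension is trivial \cite[Theorem 3.4.1]{Ber93}. Consider the \'etale morphism
\[\Gamma=\{(x,u,x'):z(x')=z(x)+u\}\longrightarrow\Omega\times\BA^n.\]
Let $x\in\Omega[\rho]$, and view $B=\BB^n(\rho)_{\mathcal H(x)}$ as a compact subset of the fiber of $\Omega\times\BA^n$ over $x$. Let $\Gamma_0$ be the connected component of $\Gamma|_B$ through the rational point $(x,0,x)$. Having a rational point, $\Gamma_0$ is geometrically connected (see \cite[\S7]{Duc}). Over $L$, the lift is a section with open and closed image, so $\Gamma_{0,L}\to B_L$ is an isomorphism. Hence $\Gamma_0\to B$ is bijective with trivial residue field extensions, and it is an isomorphism.

It follows that $\Gamma\to\Omega\times\BA^n$ is a local isomorphism at each point of $\Gamma_0$. Since $B$ is compact, the section over $B$ extends to a neighborhood of $B$. This neighborhood contains $V\times\BB^n(s)$ for some $s>\rho$ and some neighborhood $V$ of $x$. After shrinking $V$, the section is the diagonal over $V\times\{0\}$. Thus $V\subset\Omega[s]$. By uniqueness, these local sections glue to a morphism $\Omega[\rho]\times\BB^n(\rho)\to\Omega$. Its image lies in $\Omega[\rho]$, because $v\mapsto x+(u+v)$ is a lift centered at $x+u$. The same extension argument, applied to the single point $(x,0)$ in place of $B$, shows that every $x\in\Omega$ lies in some $\Omega[s]$.
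\end{proof}

For $f\in\CO(\Omega)$, the expansion $f(x+u)=\sum_\nu(\partial_\nu f)(x)u^\nu$ defines functions $\partial_\nu f\in\CO(\Omega)$, and these satisfy the Leibniz rule for divided derivatives. The next lemma is the analogue of a theorem of Cartan and Thullen \cite{CT}, with the same proof.

\begin{lem}
\label{CaTh}
Let $W$ be a Riemann domain and $\rho>0$.
\begin{enumerate}[(1)]
\item If $W$ is Stein, then the hull in $W$ of a compact subset of $W[\rho]$ lies in $W[\rho]$, and $W[\rho]$ is Stein.
\item If $W$ is ind-Stein, then so is $W[\rho]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(U_m)$ be a Stein exhaustion of $W$. For $s>\rho$, put
\[F_{m,s}=\{x\in U_m:\ |\partial_\nu f(x)|\,s^{|\nu|}\le|f|_{U_m}\text{ for all }\nu\text{ and all }f\in\CO(W)\}.\]
This set is compact and is its own hull. For $x\in F_{m,s}$, Taylor expansion at $x$ is a homomorphism $\CO(W)\to\CO(\BB^n(\rho)_{\mathcal H(x)})$ bounded by $|\cdot|_{U_m}$. It extends to $\CO(U_m)$ by density and gives a lift of the polydisc. So $F_{m,s}\subset W[\rho]$.

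Conversely, a compact set $K\subset W[\rho]$ lies in $W[s]$ for some $s>\rho$, and the compact set $K+\BB^n(s)$ lies in some $U_m$. Cauchy's inequalities give $K\subset F_{m,s}$. This proves the assertion on hulls. It also shows that $W[\rho]=\bigcup_mF_{m,\rho+1/m}$ is $\sigma$-compact, so Lemma \ref{Runge} applies.

(2) If $W$ is the increasing union of the $W_j$, then $W[\rho]=\bigcup_jW_j[\rho]$, because closed polydiscs are compact.
\end{proof}

\subsection{Generalized limits}

We will need a substitute for Montel's theorem. Since $C$ is spherically complete, Ingleton's Hahn--Banach theorem \cite[Proposition 9.2]{NFA} gives a linear form $\operatorname{Lim}$ of norm $1$ on the bounded sequences in $C$ that extends the usual limit.

\begin{lem}
\label{Montel}
Let a smooth space $\Omega$ be the union of open subsets $N_1\subset N_2\subset\cdots$, and let $f_m\in\CO(N_m)$ satisfy $|f_m|\le M$. Then there is $f\in\CO(\Omega)$ with $|f|\le M$ and $f(x)=\operatorname{Lim}_mf_m(x)$ for all $x\in\Omega(C)$.
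\end{lem}

\begin{proof}
Note that $\operatorname{Lim}$ ignores the finitely many undefined terms. Every point has an affinoid neighborhood $U$ and a closed immersion $y:U\to\BB^N$ with $|y|<1$ at that point. For large $m$ we can write $f_m|_U=\sum_\nu c_{m,\nu}y^\nu$, where, by the open mapping theorem, the $c_{m,\nu}$ are bounded independently of $m$ and $\nu$. The series $\sum_\nu(\operatorname{Lim}_mc_{m,\nu})y^\nu$ converges on $U\cap\{|y|<1\}$. By continuity of $\operatorname{Lim}$, it has the required values at $C$-points. These local functions therefore glue.
\end{proof}

\section{Theory of Bounded Functions}

\subsection{Cousin problems on finite \'etale covers of the polydisc}

This subsection contains the estimate on which the paper rests. We use the following results of Scholze.

\begin{thm}[\cite{Sch}, Proposition 5.20, Theorems 6.3 and 7.9]
\label{Perf}
The algebra $S=C\langle t_1^{1/p^\infty},\dots,t_n^{1/p^\infty}\rangle$ is perfectoid. Finite \'etale algebras over perfectoid $C$-algebras are perfectoid, and so are rational localizations. If $R$ is perfectoid, then $H^1(\operatorname{Spa}(R,R^\circ),\CO^+)$ is killed by the maximal ideal of $C^\circ$.
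\end{thm}

The topology of a perfectoid algebra is defined by its spectral norm, and we always use this norm. Continuous homomorphisms do not increase it.

\begin{prop}
\label{Key}
Given $n$ and $0<\rho<1$, there is a constant $M(n,\rho)\ge1$ with the following property. Let $t:U\to\BB^n$ be finite \'etale and let $g\in\CO(U)$. Put $V'=\{|g|\le1\}$ and $V''=\{|g|\ge1\}$. Every $h\in\CO(V'\cap V'')$ with $|h|\le1$ can be written as
\[h=h'-h'',\qquad h'\in\CO(V'),\quad h''\in\CO(V''),\]
in such a way that $|h'(x)|\le M(n,\rho)$ at each $x\in V'(C)$ through which $t:V'\to\BB^n$ has a section over $t(x)+\BB^n(\rho)$, and likewise for $h''$ and $V''$.
\end{prop}

\begin{proof}
Let $T=\CO(\BB^n)$. The monomials $t^\alpha$, with $\alpha\in(\BZ[1/p]\cap[0,1))^n$, form an orthonormal basis of $S$ over $T$. For an affinoid space $V$ over $\BB^n$, put
\[S_V=\CO(V)\hot_TS=\widehat{\bigoplus}_\alpha\,\CO(V)\,t^\alpha,\]
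and let $\tau:S_V\to\CO(V)$ be the coefficient of $t^0$. This is a continuous $\CO(V)$-linear retraction, functorial in $V$.

The algebra $S_U$ is finite \'etale over $S$, and $S_{V'}$, $S_{V''}$, $S_{V'\cap V''}$ are rational localizations of it. By Theorem \ref{Perf} and the Mayer--Vietoris sequence for $\CO^+$, we have $h=H'-H''$ with $H'\in S_{V'}$ and $H''\in S_{V''}$ of norm at most $2$. Put $h'=\tau(H')$ and $h''=\tau(H'')$. Then $h=h'-h''$.

It remains to bound $\tau$. For $w\in\BB^n(C)$ with non-zero coordinates, let $B_w$ be the polydisc defined by $|t_i-w_i|\le\rho|w_i|$ for all $i$. The algebra $S_{B_w}$ is perfectoid, so the linear form $H\mapsto\tau(H)(w)$ on it has a finite norm $c_w$. We claim that $c_w$ does not depend on $w$. Choose compatible $p$-power roots of the $w_i$, and let $\mathbf 1=(1,\dots,1)$. Since $|w_1\cdots w_n|\le|w^\alpha|\le1$ for all $\alpha$ in the index set, the substitution $t_i^{1/p^m}\mapsto w_i^{1/p^m}t_i^{1/p^m}$ defines an isomorphism of topological algebras $S_{B_w}\to S_{B_{\mathbf 1}}$. It preserves spectral norms and matches the two linear forms. So $c_w=c_{\mathbf 1}$.

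Let $x$ be as in the statement, and assume first that $w=t(x)$ has non-zero coordinates. The section restricts to a morphism $B_w\to V'$ over $\BB^n$. Pulling back $H'$ along it, we get $|h'(x)|\le2c_{\mathbf 1}$. If some coordinate of $t(x)$ vanishes, approximate $x$ by other points of the same section. The argument for $h''$ is the same, so we can take $M(n,\rho)=2c_{\mathbf 1}$.
\end{proof}

The next lemma allows us to apply this to affinoids that are not finite over the polydisc.

\begin{lem}
\label{Nagata}
Let $U$ be an affinoid domain in a Riemann domain, with $|z|_U\le1$. Let $K\Subset U$ be compact and $\epsilon>0$. There is a finite \'etale morphism $t:U\to\BB^n$ with $|t-z|_K<\epsilon$.
\end{lem}

\begin{proof}
Write $\tilde A$ for the reduction of $A=\CO(U)$, and $\tilde C$ for the residue field of $C$. Recall that a homomorphism of affinoid algebras is finite if and only if its reduction is \cite[6.3.5/1]{BGR}. Choose a closed immersion $y:U\to\BB^N$ with $|y|_K<1$. Then $\tilde A$ is finite over $\tilde C[\tilde y]$ and has dimension $n$. By Noether normalization over the infinite field $\tilde C$, there are $C^\circ$-linear combinations $P_1,\dots,P_n$ of the $y_j$ such that $\tilde A$ is finite over $\tilde C[\tilde P]$. Note that $|P|_K<1$. We set
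\[t_i=z_i+P_i^{\,q},\]
where $q$ is a large power of $p$. Then $|t-z|_K\le|P|_K^q<\epsilon$. The Jacobian matrix $\partial t/\partial z$ differs from the identity by a matrix of norm at most $|q|\cdot|\partial P/\partial z|_U<1$, so it is invertible.

We now show that $t$ is finite. Each $\tilde z_i$ satisfies a monic equation whose coefficients are polynomials in $\tilde P$, say of degree at most $d$. Take $q>d$. Map $\tilde A$ to a field with a valuation that is trivial on $\tilde C$, and suppose that $\mu=\max_j|\tilde P_j|>1$. Then $|\tilde z_i|\le\mu^d$ for all $i$, and so $\max_j|\tilde t_j|=\mu^q>1$. Hence any valuation ring that contains the image of $\tilde C[\tilde t]$ also contains the images of the $\tilde P_j$. Therefore the $\tilde P_j$ are integral over $\tilde C[\tilde t]$, and $\tilde A$ is finite over $\tilde C[\tilde t]$.
\end{proof}

\subsection{Cousin problems on thick domains}

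We now pass from affinoids to open domains, first to ind-Stein ones and then to those glued from ind-Stein pieces.

\begin{notation}
For a smooth space $\Omega$, we denote by $\Ob(\Omega)$ the Banach algebra of bounded analytic functions, with the supremum norm $\|\cdot\|$.
\end{notation}

\begin{dfn}
A Riemann domain $\Omega$ is \emph{thick} if $z$ is bounded and $\Omega=\Omega[\rho]$ for some $\rho>0$. Let $\Omega$ be thick.
\begin{enumerate}[(1)]
\item $\Omega$ has the \emph{Cousin property} if, for all $g\in\Ob(\Omega)$ and all $0<a<b$, the difference map
\[\Ob(\{|g|<b\})\oplus\Ob(\{|g|>a\})\to\Ob(\{a<|g|<b\})\]
is surjective.
\item $\Omega$ has \emph{complexity at most $m$} if there are $g_1,\dots,g_m\in\Ob(\Omega)$ and real numbers $0<a_i<b_i$ such that all the $2^m$ \emph{cells} are ind-Stein. A cell is the open subset obtained by imposing, for each $i$, one of the two conditions $|g_i|<b_i$ and $|g_i|>a_i$.
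\end{enumerate}
\end{dfn}

\begin{rem}
\label{Thick}
If $\Omega=\Omega[\rho]$ and $g\in\Ob(\Omega)$, then Cauchy's inequalities give
\begin{equation}
\label{Lip}
|g(x+u)-g(x)|\le\|g\|\,|u|/\rho\qquad(|u|\le\rho).
\end{equation}
So the subsets $\{|g|<b\}$ and $\{|g|>a\}$ of a thick domain are thick. By Remark \ref{Stable}, passing to these subsets does not increase the complexity. Neither does taking the product with $\BD$, extending scalars to a larger big field, or passing to a hyperplane section $\{z_n=w_n\}$, viewed as a Riemann domain over $\BA^{n-1}$. A product of two thick domains of finite complexity is again thick of finite complexity.
\end{rem}

\begin{prop}
\label{CousinStein}
A thick ind-Stein domain $\Omega$ has the Cousin property.
\end{prop}

\begin{proof}
Let $h$ be a function on $\{a<|g|<b\}$ with $|h|\le1$. After rescaling $z$ and $g$, we may assume that $|z|\le1$ and $a<1<b$. By (\ref{Lip}) we can choose $\rho<1$ such that $\Omega=\Omega[\rho]$ and $|g(x+u)-g(x)|<1$ for $|u|\le\rho$. Then the sets $\{|g|\le1\}$ and $\{|g|\ge1\}$ are stable under translation by $\BB^n(\rho)$.

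Let $N\subset\Omega$ be a relatively compact open subset. The compact set $K=\overline N+\BB^n(\rho)$ lies in a Stein open subset, so $K\Subset U$ for some affinoid domain $U$. Lemma \ref{Nagata} gives a finite \'etale morphism $t:U\to\BB^n$ with $|t-z|_K<\rho$. For $x\in N(C)$, the map $u\mapsto t(x+u)-t(x)$ differs from the identity by less than $\rho$, and so it is an automorphism of $\BB^n(\rho)$. Thus $t$ has a section through $x$ over $t(x)+\BB^n(\rho)$, with image $x+\BB^n(\rho)$.

Apply Proposition \ref{Key} to the restriction of $h$ to $U\cap\{|g|=1\}$. We obtain $h'$ and $h''$, bounded by $M(n,\rho)$ on $N\cap\{|g|\le1\}$ and $N\cap\{|g|\ge1\}$ respectively. Extend $h'$ to $N\cap\{|g|<b\}$ by the formula $h+h''$, and extend $h''$ to $N\cap\{|g|>a\}$ by the formula $h'-h$. This solves the problem on $N$, with a bound that does not depend on $N$. Now let $N$ run through an exhaustion of $\Omega$ and apply Lemma \ref{Montel} to both sequences of solutions. The identity $h=h'-h''$ is preserved, since $\operatorname{Lim}$ is linear.
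\end{proof}

\begin{lem}
\label{Ext}
Let $\Omega$ have the Cousin property, and let $g\in\Ob(\Omega)$ and $b>0$. There is a constant $M$ such that every $f\in\Ob(\{|g|<b\})$ agrees on $\{g=0\}$ with some $F\in\Ob(\Omega)$ satisfying $\|F\|\le M\|f\|$.
\end{lem}

\begin{proof}
On $\{b/2<|g|<b\}$ write $f/g=h'-h''$. By the open mapping theorem we can bound $\|h'\|$ and $\|h''\|$ by a constant times $\|f\|$. The function $f-gh'$ on $\{|g|<b\}$ and the function $-gh''$ on $\{|g|>b/2\}$ glue to the desired $F$.
\end{proof}

\begin{lem}
\label{Glue}
Let $\Omega$ be thick, $g\in\Ob(\Omega)$ and $0<a<b$. Put $\Omega'=\{|g|<b\}$ and $\Omega''=\{|g|>a\}$. If $\Omega'\times\BD$ and $\Omega''\times\BD$ have the Cousin property, then
\[\Ob(\Omega'\cap\Omega'')=\Ob(\Omega')+\Ob(\Omega'').\]
\end{lem}

\begin{proof}
Choose $\alpha,\beta\in C$ with $|\alpha|=a$ and $|\beta|=b$, and let $w$ be the coordinate on $\BD$. We claim that there is a constant $M$ such that every $h\in\Ob(\Omega'\cap\Omega'')$ has two locally uniformly convergent expansions
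\begin{align}
h&=\sum_{j\ge0}h_j'\,(\alpha/g)^j,&&h_j'\in\Ob(\Omega'),\quad\|h_j'\|\le M\|h\|,\label{Exp1}\\
h&=\sum_{j\ge0}h_j''\,(g/\beta)^j,&&h_j''\in\Ob(\Omega''),\quad\|h_j''\|\le M\|h\|.\label{Exp2}
\end{align}
On the subset $\{|gw-\alpha|<a\}$ of $\Omega'\times\BD$ we have $|g|>a$, so $h$ defines a bounded function there. By Lemma \ref{Ext}, it agrees on $\{gw=\alpha\}$ with a function on $\Omega'\times\BD$ of norm at most $M\|h\|$. Expanding this function in powers of $w$ and substituting $w=\alpha/g$ gives (\ref{Exp1}). We get (\ref{Exp2}) in the same way from the subset $\{|g-\beta w|<b\}$ of $\Omega''\times\BD$.

Fix an integer $r$ with $M^2(a/b)^r\le1/2$. The first $r$ terms of (\ref{Exp2}) are bounded on $\Omega''$, because $g$ is bounded. So
\[h=f''+(g/\beta)^r\,\tilde h,\qquad f''\in\Ob(\Omega''),\quad\|\tilde h\|\le M\|h\|.\]
Expanding $\tilde h$ by (\ref{Exp1}), we obtain
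\[(g/\beta)^r\,\tilde h=\sum_{j\le r}\tilde h_j'\,\alpha^j\beta^{-r}g^{r-j}+(\alpha/\beta)^r\sum_{j>r}\tilde h_j'\,(\alpha/g)^{j-r}.\]
The first sum is a function $f'\in\Ob(\Omega')$. The second term has norm at most $M^2(a/b)^r\|h\|$ on $\Omega'\cap\Omega''$. Hence $\|h-f'-f''\|\le\|h\|/2$, while $\|f'\|$ and $\|f''\|$ are at most a fixed multiple of $\|h\|$. Repeating this with the remainder and summing the resulting series proves the lemma.
\end{proof}

\begin{prop}
\label{Cousin}
A thick domain $\Omega$ of finite complexity has the Cousin property.
\end{prop}

\begin{proof}
We argue by induction on the complexity $m$. The case $m=0$ is Proposition \ref{CousinStein}. For $m>0$, put $\Omega'=\{|g_m|<b_m\}$ and $\Omega''=\{|g_m|>a_m\}$. These domains and their products with $\BD$ are thick of complexity at most $m-1$, so they have the Cousin property.

Let $g\in\Ob(\Omega)$, and let $h$ be bounded on $\{a<|g|<b\}$. Choose bounded solutions $h=u'-v'$ on $\Omega'$ and $h=u''-v''$ on $\Omega''$. The functions $u'-u''$ and $v'-v''$ glue to an element of $\Ob(\Omega'\cap\Omega'')$. By Lemma \ref{Glue}, this element equals $f'-f''$ with $f'\in\Ob(\Omega')$ and $f''\in\Ob(\Omega'')$. The solutions $(u'-f',v'-f')$ and $(u''-f'',v''-f'')$ agree over $\Omega'\cap\Omega''$, and give a bounded solution on $\Omega$.
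\end{proof}

\subsection{Extension and division}

The Cousin property yields enough bounded functions to distinguish the sheets of a Riemann domain.

\begin{prop}
\label{Div}
Let $\Omega$ be a thick domain of finite complexity, and let $w\in C^n$.
\begin{enumerate}[(1)]
\item Every bounded function on $H=\{z_n=w_n\}$ extends to a bounded function on $\Omega$.
\item If $f\in\Ob(\Omega)$ vanishes on the (possibly empty) fiber $z^{-1}(w)$, then $f$ lies in the ideal of $\Ob(\Omega)$ generated by $z_1-w_1,\dots,z_n-w_n$.
\item There is $E\in\Ob(\Omega\times\Omega)$ that equals $1$ on the diagonal and $0$ on the rest of $\Omega\times_{\BA^n}\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\rho$ with $\Omega=\Omega[\rho]$.

(1) The morphism $x\mapsto x+(0,\dots,0,w_n-z_n(x))$ retracts $\{|z_n-w_n|<\rho\}$ onto $H$. Pull the function back along it, and apply Lemma \ref{Ext} and Proposition \ref{Cousin}.

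(2) We use induction on $n$. For $n=0$ we have $f=0$. For $n>0$, the inductive hypothesis on $H$ and part (1) allow us to assume that $f$ vanishes on $H$. Since $H$ is reduced, $f=(z_n-w_n)f_1$ with $f_1\in\CO(\Omega)$. For $x\in\Omega(C)$, the Gauss norm on the polydisc $x+\BB^n(\rho)$ is multiplicative, and $z_n-w_n$ has Gauss norm at least $\rho$. Therefore $|f_1(x)|\le\|f\|/\rho$.

(3) Write $z$ and $z'$ for the coordinates on the two factors, and regard $\Omega\times\Omega$ as a Riemann domain by means of $(z',z-z')$. It is thick of finite complexity, and $\Omega\times_{\BA^n}\Omega$ is obtained from it by $n$ successive hyperplane sections. The diagonal is open and closed in this fiber product. Extend its characteristic function by applying (1) $n$ times.
\end{proof}

\section{Main Theorem}

We first treat thick domains, then arbitrary Riemann domains, and finally domains over a smooth Stein space.

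\begin{prop}
\label{ThickStein}
Over a big field $C$, every thick domain $\Omega$ of finite complexity is Stein.
\end{prop}

\begin{proof}
The space $\Omega$ is a finite union of ind-Stein cells, so it is $\sigma$-compact. Let $K$ be a finite union of affinoid domains $W_j$. By Lemma \ref{Runge}, it is enough to show that $\widehat K$ is compact.

Let $A=\prod_j\CO(W_j)$, and let $B\subset A$ be the closure of the image of $\CO(\Omega)$. The spectrum $\CM(B)$ is compact \cite[Theorem 1.2.1]{Ber90}, and evaluation defines a map $\iota:\widehat K\to\CM(B)$. As $\widehat K$ is closed, it suffices to prove the following:
\begin{quote}
Every point of $\CM(B)$ has an open neighborhood $N$ such that $\iota^{-1}(N)$ lies in an affinoid domain of $\Omega$.
\end{quote}
Represent the point by a continuous homomorphism $\chi:B\to L$, where $L$ is a big extension of $C$. Put $w=\chi(z)\in L^n$.

\emph{Step 1: we attach to $\chi$ a point of $\Omega$ over $w$.} By Lemma \ref{Expand}, restriction maps $\CO(\Omega_L)$ into $B\hot L$. So $\chi$ induces a homomorphism of $L$-algebras $\chi_L:\CO(\Omega_L)\to L$.

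Let $E$ be as in Proposition \ref{Div} (3). For each affinoid domain $W\subset\Omega$, Lemma \ref{Expand} shows that $E$ restricts to an element $E_W\in\CO(W)\hot B$. The functions $(1\otimes\chi)(E_W)$ glue to a function $e\in\CO(\Omega_L)$. The algebra $\CO(W)\hot B$ is closed in $\CO(W)\hot A$, so the spectral radius of $E_W$ is at most $\|E\|$. Hence $e$ is bounded.

We claim that $\chi_L(e)=1$. The restriction $E_K\in A\hot A$ of $E$ lies in $A\hot B$, and by symmetry also in $B\hot A$. Since $A$ is of countable type, there is a continuous projection $Q$ of $A$ onto $B$ \cite[Proposition 10.5]{NFA}. Then $E_K=(Q\otimes Q)(E_K)$ lies in $B\hot B$. Multiplication sends $E_K$ to the restriction of $E$ to the diagonal, which is $1$. Therefore
\[\chi_L(e)=(\chi\otimes\chi)(E_K)=\chi(1)=1.\]
On the other hand, $\chi_L$ kills every $z_i-w_i$. By Proposition \ref{Div} (2), applied over $L$, there is a point $y\in\Omega(L)$ with $z(y)=w$ and $e(y)\ne0$.

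\emph{Step 2: we construct $N$.} Let $W$ be an affinoid neighborhood of the image of $y$ in $\Omega$, and let $W^\circ$ be its topological interior. Fix $0<\epsilon<|e(y)|$. Choose $u_1,\dots,u_r\in\CO(W)$ and $v_1,\dots,v_r\in\CO(\Omega)$ such that
\begin{equation}
\label{Approx}
\Big\|E_W-\sum_iu_i\otimes v_i\Big\|<\epsilon\quad\text{in }\CO(W)\hot B.
\end{equation}
Let $s_1,\dots,s_r$ be the coordinates on $\BA^r$. Let $G\subset\BA^{n+r}$ be the image, under the \'etale morphism $z\times\mathrm{id}$, of the open set
\[\Big\{\Big|\sum_iu_is_i\Big|>\epsilon\Big\}\subset W^\circ\times\BA^r.\]
Then $G$ is open. Let $N$ be its preimage under the continuous map $(z,v):\CM(B)\to\BA^{n+r}$. By (\ref{Approx}) we have $|\sum_iu_i(y)\chi(v_i)|=|e(y)|>\epsilon$. Together with $z(y)=\chi(z)$, this shows that $N$ contains the given point.

Now let $x\in\widehat K$ with $\iota(x)\in N$. By the definition of $G$, there are a field extension $L'$ of $C$, a point $x'\in\Omega(L')$ over $x$, and a point $y'\in W(L')$, such that
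\[z(y')=z(x')\qquad\text{and}\qquad\Big|\sum_iu_i(y')v_i(x')\Big|>\epsilon.\]
Evaluation at $(y',x')$ is a continuous homomorphism on $\CO(W)\hot B$. It sends $E_W$ to $E(y',x')$, as one sees from the expansion of $E$ on $W\times\Omega$ given by Lemma \ref{Expand}. So (\ref{Approx}) gives $E(y',x')\ne0$. By the choice of $E$, this forces $y'=x'$. Thus $\iota^{-1}(N)\subset W$.
\end{proof}

\begin{prop}
\label{Riemann}
Let $z:\Omega\to\BA^n_k$ be \'etale and locally ind-Stein. Then $\Omega$ is Stein.
\end{prop}

\begin{proof}
By Lemma \ref{Descent}, we may replace $k$ by a big field. Fix $R>1$. We first show that, for all sufficiently small $\rho$, the thick domain
\[\Omega(R,\rho)=\Omega[\rho]\cap\{|z|<R\}\]
has finite complexity.

Call an open set $V\subset\BA^n$ good if $z^{-1}(V)$ is ind-Stein. The space $\BB^n(R)$ is compact, and its topology is generated by the functions $|g|$, where $g$ runs through the polynomials. By Lebesgue's covering lemma, there are polynomials $g_1,\dots,g_l$ and $\eta>0$ with the following property: any subset of $\BB^n(R)$ on which every $|g_i|$ varies by at most $2\eta$ lies in a good open set. Choose an integer $J$ with $J\eta\ge|g_i|_{\BB^n(R)}$ for all $i$, and consider the cells of the open polydisc $\{|z|<R\}$ defined by the triples
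\[(g,a,b)=(g_i,\ j\eta,\ (j+1)\eta),\qquad1\le i\le l,\quad1\le j\le J.\]
A cell $Q$ cannot contain both a point where $|g_i|\le j\eta$ and a point where $|g_i|\ge(j+1)\eta$. So every $|g_i|$ varies by at most $2\eta$ on $Q$, and $Q$ lies in a good open set. By Remark \ref{Stable}, $z^{-1}(Q)$ is ind-Stein. For small $\rho$, all the cells $Q$ are stable under translation by $\BB^n(\rho)$. Then
\[\Omega[\rho]\cap z^{-1}(Q)=\big(z^{-1}(Q)\big)[\rho],\]
and this is ind-Stein by Lemma \ref{CaTh} (2). So $\Omega(R,\rho)$ has finite complexity, and by Proposition \ref{ThickStein} it is Stein.

Choose $R_j\uparrow\infty$ and $\rho_j\downarrow0$, with $\rho_1<1<R_1$, such that each $\Omega_j=\Omega(R_j,\rho_j)$ is Stein. These open sets increase and cover $\Omega$, and
\[\Omega_j=\Omega_{j+1}[\rho_j]\cap\{|z|<R_j\}.\]
By Lemma \ref{CaTh} (1), the hull in $\Omega_{j+1}$ of a compact subset of $\Omega_j$ is a compact subset of $\Omega_j$. We conclude by Lemma \ref{Runge}.
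\end{proof}

\begin{thm}
\label{Main}
Let $k$ be a complete, non-trivially valued non-archimedean field of positive residue characteristic. Let $X$ be a smooth Stein space over $k$, and let $\pi:\Omega\to X$ be \'etale and locally ind-Stein. Then $\Omega$ is Stein. In particular, every locally Stein open subset of $X$ is Stein.
\end{thm}

\begin{proof}
Let $(U_m)$ be a Stein exhaustion of $X$. For $m\ge2$, choose a closed immersion $y:U_m\to\BB^N$ with $|y|<1$ on $U_{m-1}$. By density we may take $y\in\CO(X)^N$. Then $X_m=U_m\cap\{|y|<1\}$ is open in $X$, and it is Stein because it is closed in $\BD^N$. Put $\Omega_m=\pi^{-1}(X_m)$. The morphism $y\circ\pi$ has discrete fibers on $\Omega_m$, and the hull in $X$ of a compact subset of $X_m$ lies in $X_m$. By Lemma \ref{Runge}, it is therefore enough to show that each $\Omega_m$ is Stein.

The tangent bundle of $U_m$ is a direct summand of the trivial bundle of rank $N$. Let $\CN\subset U_m\times\BA^N$ be the total space of a complement, and define
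\[\phi:\CN\to\BA^N,\qquad\phi(x,v)=y(x)+v.\]
The differential of $\phi$ is invertible along the zero section, and hence on the affinoid $\CN_\epsilon=\{|v|\le\epsilon\}$ for some small $\epsilon\in|k^\times|$. So $\phi$ induces an \'etale morphism
\[\psi:\ \Omega^\sharp=\{(x,v)\in\Omega_m\times\BA^N:\ (\pi(x),v)\in\CN,\ |v|<\epsilon\}\longrightarrow\BA^N.\]

We check that $\psi$ is locally ind-Stein. Let $\xi\in\BA^N$. The fiber of $\CN_\epsilon$ over $\xi$ is finite. Choose pairwise disjoint open neighborhoods $N_i\subset\CN_\epsilon$ of its points, such that $N_i$ projects into an open set $V_i\subset X$ with $\pi^{-1}(V_i)$ ind-Stein. Since $\CN_\epsilon$ is compact, $\xi$ has a neighborhood $V$ with $\CN_\epsilon\cap\phi^{-1}(V)\subset\bigcup_iN_i$. We can take $V$ to be defined by finitely many inequalities $|g|<b$ and $|g|>a$, with $g$ a polynomial and $a,b>0$.

The part of $\Omega^\sharp$ over $V_i$ is a closed subspace of the product of $\pi^{-1}(V_i)$, $X_m$ and an open polydisc, so it is ind-Stein. The same then holds for its intersection with $\psi^{-1}(V)$. The part of $\psi^{-1}(V)$ that maps to $N_i$ is open and closed in this intersection. Thus $\psi^{-1}(V)$ is a finite disjoint union of ind-Stein spaces.

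By Proposition \ref{Riemann}, $\Omega^\sharp$ is Stein. Hence so is its closed subspace $\{v=0\}=\Omega_m$.
\end{proof}

\begin{cor}
\label{Union}
Let $\Omega$ be \'etale over a smooth Stein space. If $\Omega$ is the union of an increasing sequence of Stein open subsets, then $\Omega$ is Stein. In particular, $\Omega$ is Stein as soon as it is a union of affinoid domains $U_1\Subset U_2\Subset\cdots$, with no density condition.
\end{cor}

\begin{proof}
The first statement is a special case of Theorem \ref{Main}. For the second, choose a closed immersion $y:U_{m+1}\to\BB^N$ with $|y|_{U_m}<1$. Then $U_{m+1}\cap\{|y|<1\}$ is a Stein open subset lying between $U_m$ and $U_{m+1}$.
\end{proof}

Following de Jong \cite{dJ}, a morphism $\pi:\Omega\to X$ is an \emph{\'etale covering space} if $X$ is covered by open sets $V$ such that $\pi^{-1}(V)$ is a disjoint union of finite \'etale covers of $V$.

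\begin{cor}
\label{Cover}
A connected \'etale covering space of a smooth Stein space is Stein.
\end{cor}

\begin{proof}
By Remark \ref{Stable}, the Stein open subsets form a basis of the topology of $X$. So we can cover $X$ by countably many Stein open sets $V_i$ as in the definition. Each of the finite covers that make up $\pi^{-1}(V_i)$ is Stein. Its intersection with any $\pi^{-1}(V_j)$ is $\sigma$-compact, so it meets only countably many of the other finite covers. Since $\Omega$ is connected, there are only countably many in all. Hence each $\pi^{-1}(V_i)$ is ind-Stein, and Theorem \ref{Main} applies.
\end{proof}

\end{document}
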